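\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm,algpseudocode}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}{Claim}
\newtheorem{observation}{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\ALG}{\textsc{RS-Cover}}

\title{\bfseries A Round-Optimal Algorithm for the Submodular Cover Problem\\ in MapReduce and Data Streams}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to a constant factor, how many MapReduce rounds it takes to approach the greedy guarantee for the Submodular Cover problem. We do the same for streaming passes with polynomial memory. Let $m$ be the number of elements, $k^*$ the size of an optimal cover, $L=\ln(1/\eps)$ and $\phi(x)=e^x-1-x$. Greedy reaches a $1-\eps$ fraction of the target utility with $\lceil Lk^*\rceil$ elements. Our algorithm, \emph{Reweighted Sample Cover} (\ALG), does so with $\lceil(L+2\phi(L/p))k^*\rceil$ elements in $p$ passes or $p+1$ rounds, storing roughly $\sqrt{mk^*}$ elements per machine. Conversely, with the same number of passes or rounds and polynomially many oracle calls, no algorithm beats the ratio $L+2\phi(L/(14p))$. This holds even if every machine can store a small constant fraction of the data.

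For monotone submodular maximization under a cardinality constraint, it follows that $\Theta(1/\sqrt\eta)$ MapReduce rounds are necessary and sufficient for a $(1-1/e-\eta)$-approximation. The previous upper bound was $O(1/\eta)$, and it was open whether the number of rounds has to grow at all.
\end{abstract}

\section{Introduction}

We study the \emph{Submodular Cover} (SC) problem on data sets that do not fit in the memory of one machine. The task is to select as few elements as possible whose utility, given by a monotone submodular function, reaches a target $Q$. The data is either read in passes or spread over machines that communicate in rounds, and passes and rounds are the expensive resource.

The benchmark is Wolsey's greedy algorithm~\cite{Wol82}. Stopped at utility $(1-\eps)Q$, it returns a set about $\ln(1/\eps)$ times larger than an optimal cover. However, it has to inspect all the data before each choice. Norouzi-Fard, Bazzi, El Halabi, Bogunovic, Hsieh and Cevher~\cite{NBB16} showed that one pass with a fixed threshold reaches the same utility with ratio $2/\eps$. They also proved that a good approximation of an \emph{exact} cover of $m$ elements in $p$ passes requires memory about $m^{1/p}$.

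This leaves an exponential gap between one pass and greedy. How quickly can the gap be closed as passes or rounds are added? The question is most pressing when the memory is a power of $m$, as it is in MapReduce. Its best-known special case asks whether a fixed number of MapReduce rounds can attain the greedy ratio $1-1/e$ for submodular maximization. The work on that problem~\cite{KMVV15,MZ15,BENW16,LV19} left this open, as far as we know even for two rounds.

\subsection{Our Contribution}

We answer these questions. Throughout the paper,
\[
L=\ln(1/\eps),\qquad \phi(x)=e^x-1-x .
\]
Our algorithm \ALG{} has ratio $L+2\phi(L/p)$. It uses $p$ passes or $p+1$ rounds, and memory roughly $\sqrt{mk^*}$, where $k^*$ is the optimal size. In a stream, the dependence on $m$ can be lowered to $m^{1/d}$ for any integer $d\ge2$, and the ratio becomes $L+d\,\phi(L/p)$.

We then prove that no algorithm with $p$ passes or $p+1$ rounds has ratio below $L+2\phi(L/(14p))$. The bound is in the usual value oracle model, in which a machine can evaluate the utility only on elements that it holds. It allows any memory $o(m)$, polynomially many machines and oracle calls, random partitioning, and unlimited duplication. Three consequences are the following.
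\begin{itemize}
\item For $\eps\le1/2$, the best ratio is $\Theta(\ln(1/\eps)+\eps^{-1/p})$, with absolute constants.
\item For $p\ge L$, the best ratio exceeds that of greedy by $\Theta(L^2/p^2)$.
\item A $(1-1/e-\eta)$-approximation for cardinality-constrained maximization takes $\Theta(1/\sqrt\eta)$ rounds. It also takes $\Theta(1/\sqrt\eta)$ passes when the memory grows as any fixed power of $m$ below one.
\end{itemize}

\subsection{Related work}

For streaming maximization with budget $k$, one pass gives ratio $1/2$ up to an arbitrarily small loss~\cite{BMKK14}, and this is optimal~\cite{FNSZ23}. With $O(1/\eta)$ passes one gets $1-1/e-\eta$~\cite{MV19,NTM18}. Hajiaghayi, Mittal and Monemizadeh~\cite{HMM26} recently showed that $\Omega(1/\eta)$ passes are needed when the memory is subquadratic in $k$. Our results show that polynomial memory reduces this number quadratically, and no further.

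\paragraph{Partial covers in streams.}
Emek and Ros\'en~\cite{ER14} and Chakrabarti and Wirth~\cite{CW16} studied partial set cover in the semi-streaming model. There, $p$ passes give ratio $O(p\,\eps^{-1/p})$, which is tight up to a factor polynomial in $p$. Assadi and Sundaresan~\cite{AS26} treat the pass complexity of covering the entire universe. These papers concern explicit set systems and count memory in bits.

\paragraph{Distributed submodular optimization.}
Distributed SC was introduced by Mirzasoleiman et al.~\cite{MKBK15}. The closest result to ours is by Epasto, Mirrokni and Zadimoghaddam~\cite{EMZ17}. They obtain a ratio of about $p\,\eps^{-1/p}$ with $p$ distributed rounds, and a lower bound of $\Omega(1/\eps)$ for one such round. For maximization, two rounds give $0.545$~\cite{MZ15}, and $O(1/\eta)$ rounds give $1-1/e-\eta$~\cite{BENW16,LV19}. The round lower bound of Assadi and Khanna~\cite{AK18} assumes an adversarial partition and communication $m^{O(1/p)}$. Lower bounds on adaptivity~\cite{BS18,LLV20} do not apply to MapReduce, because a machine can make many adaptive calls within one round.

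\paragraph{Borrowed techniques.}
\ALG{} combines thresholding~\cite{BMKK14,NBB16}, sampling and pruning~\cite{KMVV15,LV19}, and Clarkson's reweighting~\cite{Cla95,GW01} in the streaming form of~\cite{AKZ19}. Barbosa et al.~\cite{BENW16} already exploit the fact that an optimal element need be discovered only once. Our new observation is that, between close thresholds, each discovery costs only a second-order term.

The lower bound uses a planted optimum as in~\cite{NW78,Fei98}, hidden layers as in~\cite{BS18,LLV20}, and Vondr\'ak's smoothing by a slowly varying cutoff~\cite{Von13}. A relative entropy bound on coverage also appears in~\cite{HMM26}. The new ingredient is a chain of rare and common elements that cannot be followed inside one machine.

\section{Problem Statement}

\paragraph{Preliminaries.}
The ground set $V$ has $m$ elements. The utility $f:2^V\to\mathbb R_{\ge0}$ has marginal gains $\Delta(e|S)=f(S\cup\{e\})-f(S)$. We assume that it is normalized ($f(\emptyset)=0$), monotone ($\Delta(e|S)\ge0$) and submodular ($\Delta(e|S)\ge\Delta(e|T)$ for $S\subseteq T$). Given $0<Q\le f(V)$, let $S^*$ be a smallest set with $f(S^*)\ge Q$, and let $k^*=|S^*|$. Every set $S$ satisfies
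\begin{equation}\label{eq:residual}
Q-f(S)\le\sum_{e\in S^*}\Delta(e|S).
\end{equation}

\paragraph{Hardness results.}
Even offline, polynomially many oracle calls cannot beat $1-1/e$ for maximization~\cite{NW78}. The logarithmic ratio for covering is optimal under standard complexity assumptions~\cite{Fei98}. The greedy guarantee is therefore the natural target.

\paragraph{Streaming and MapReduce.}
A machine holds at most $M$ elements and may call the oracle for $f$ on any subset of them. Some restriction of this kind is needed, since otherwise one machine could run greedy on the identifiers alone.

A \emph{streaming} algorithm has one machine, which sees $V$ in the same adversarial order in every pass. A \emph{MapReduce} algorithm has many machines. It first places copies of the elements on them without calling the oracle, for instance as a partition together with a common random sample~\cite{LV19}. In each round, the machines compute on what they hold. Between rounds, they exchange messages and copies of elements. In both models, the output is a set held by one machine at the end.

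\begin{definition}
An algorithm is a \emph{$(1-\eps,\beta)$-bicriteria approximation} if it returns a set $S$ with $f(S)\ge(1-\eps)Q$ and $|S|\le\lceil\beta k^*\rceil$. We call $\beta$ its \emph{ratio}.
\end{definition}

\section{A round-efficient submodular cover algorithm}

\paragraph{\ALG{} algorithm.}
The inputs are integers $p\ge1$ and $d\ge2$, and an integer estimate $k$ of $k^*$. Put
\[
b=\big\lceil(L+d\,\phi(L/p))\,k\big\rceil,\qquad B=(m/b)^{1/d},\qquad \tau_j=\eps^{j/p}\,Q/k\quad(0\le j\le p).
\]
We assume $b\le m$, since otherwise we can return $V$.

Algorithm~\ref{alg:main} works in $p$ stages. Stage $j$ begins with a \emph{greedy step} on a stored sample $P_j$, which runs until the gains drop below $\tau_j$. Ties are broken by a fixed order on $V$. A \emph{threshold step} then scans the data and takes every element whose gain is still at least $\tau_j$. The first sample $P_1$ is empty in a stream. In MapReduce, it contains each element independently with probability $B^{1-d}$.

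An element $e\notin P_j$ is \emph{overlooked} in stage $j$ if the greedy step, run on $P_j\cup\{e\}$, would have picked it. Let $c_j(e)$ be the number of stages among $2,\dots,j$ in which $e$ is overlooked. Each such stage multiplies the sampling probability of $e$ by $B$.

\begin{algorithm}[h]
\caption{\ALG}\label{alg:main}
Stop and return $S$ as soon as $f(S)\ge(1-\eps)Q$ or $|S|=b$.
\begin{algorithmic}[1]
\State $S\gets\emptyset$
\For{$j=1,\dots,p$}
  \While{some $e\in P_j$ has $\Delta(e|S)\ge\tau_j$} \Comment{greedy step}
    \State add to $S$ the element of $P_j$ with the largest gain
  \EndWhile
  \State discard $P_j$ and set $P_{j+1}\gets\emptyset$
  \For{each $e\in V$}
    \State add $e$ to $S$ if $\Delta(e|S)\ge\tau_j$ \Comment{threshold step}
    \State add $e$ to $P_{j+1}$ independently with probability $B^{c_j(e)+1-d}$
  \EndFor
\EndFor
\State \Return $S$
\end{algorithmic}
\end{algorithm}

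The counters $c_j(e)$ need not be stored. An element was overlooked in a completed greedy step exactly if it would have been preferred to one of the picks of that step, or its gain at the end of the step was at least the threshold. So $c_j(e)$ can be recomputed from the ordered list $S$ and the step boundaries, with $O(b+p)$ oracle calls.

The next section proves the following guarantee.

\begin{theorem}\label{thm:upper}
Suppose that $k\ge k^*$. With probability at least $9/10$, \ALG{} returns a set $S$ with
\[
f(S)\ge(1-\eps)Q\qquad\text{and}\qquad |S|\le b=\big\lceil(L+d\,\phi(L/p))\,k\big\rceil,
\]
using $p$ passes, memory $O(p\,b^{1-1/d}m^{1/d})$ and polynomial time. For $d=2$, it can also be run in $p+1$ MapReduce rounds on $\lceil\sqrt{m/b}\,\rceil$ machines with memory $O(p\sqrt{bm})$ each.
\end{theorem}

\section{Theoretical Bounds}

\paragraph{Lower Bound.}
We first state the limit that applies to all algorithms.

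\begin{theorem}\label{thm:lower}
Fix $p\ge1$, $\eps\in(0,1)$ and $\beta>0$, and suppose that
\[
\text{(a)}\quad\beta<L+2\phi\Big(\frac{L}{14p}\Big),\qquad\text{or}\qquad
\text{(b)}\quad\eps\le\frac12\ \text{ and }\ \beta<\frac{\eps^{-1/p}}{22}.
\]
There is a constant $c=c(p,\eps,\beta)>0$ with the following property. Let $1/c\le k\le M\le cm$, where $k$ is a multiple of $2p$. Consider any randomized $p$-pass streaming algorithm or $(p+1)$-round MapReduce algorithm with memory $M$, at most $2^{ck}$ machines and at most $2^{ck}$ oracle calls. Then there is an instance with $m$ elements, $Q=f(V)=1$ and $k^*\le k$, on which its output satisfies
\[
\Pr\big[\,|S|\le\beta k\ \text{ and }\ f(S)\ge1-\eps\,\big]\le2^{-ck}.
\]
\end{theorem}

The proof is in Section~\ref{sec:lb}. Already for $k$ of order $\log^2m$, the theorem covers all algorithms with polynomially many machines and oracle calls and memory $o(m)$.

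\paragraph{Main result and discussion.}
Theorems~\ref{thm:upper} and~\ref{thm:lower}(a) describe the same curve, up to a factor $14$ in $p$. Thus, raising the memory from about $\sqrt{mk}$ to almost $m$ saves at most a constant factor in rounds. For streams, the same holds starting from $m^{1/d}$, because $d\,\phi(x)\le2\phi(x\sqrt{d/2})$.

The idea behind Theorem~\ref{thm:upper} is as follows. A threshold step used alone can take $k\,\phi(L/p)$ more elements than the greedy analysis allows, and it can do so in each of the $p$ stages. After a greedy step, the loss is only $\phi(L/p)$ for each optimal element that was overlooked. Reweighting ensures that no element is overlooked often.

\begin{claim}\label{clm:size}
If $k\ge k^*$, then Algorithm~\ref{alg:main} returns a set with $f(S)\ge(1-\eps)Q$, for every outcome of the sampling.
\end{claim}

\begin{proof}
Call $\rho=Q-f(S)$ the residual. If stage $j$ is completed, then all gains are below $\tau_j$ from then on, by submodularity. Hence $\rho<k\tau_j$ by~\eqref{eq:residual}. Since $k\tau_p=\eps Q$, the algorithm can fail only by making $b$ picks with $\rho$ still above $\eps Q$. Suppose that this happens.

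For $j\ge2$, let $k_j$ be the number of elements of $S^*$ overlooked in stage $j$, with $k_j=0$ if the stage is not reached. Put $k_1=k$. An element whose counter equals $d-1$ is sampled with probability one, so it is never overlooked again. Therefore $\sum_jk_j\le k+(d-1)k=dk$.

Define a function $\psi$ on $(\eps Q,Q]$ by
\[
\psi(\rho)=\max\Big\{\tau_j,\ \frac{\rho-k_j\tau_{j-1}}{k-k_j}\Big\}\qquad\text{for }\rho\in I_j=(k\tau_j,k\tau_{j-1}],
\]
where the second term is omitted if $k_j=k$. On $I_j$ we have $\tau_j\le\psi\le\tau_{j-1}$, so $\psi$ is nondecreasing.

We show that a pick made at residual $\rho$ has gain $g\ge\psi(\rho)$. Let the pick be in stage $j$, so that $g\ge\tau_j$ and $\rho\le k\tau_{j-1}$. If $\rho\le k\tau_j$ or $j=1$, then $\psi(\rho)\le\tau_j$ and we are done. Otherwise $j\ge2$ and $\rho\in I_j$. Every element has gain at most $\tau_{j-1}$. An element that is not overlooked in stage $j$ has gain at most $g$. In the greedy step this holds by definition, and in the threshold step its gain is below $\tau_j$. So~\eqref{eq:residual} gives
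\[
\rho\le(k-k_j)\,g+k_j\tau_{j-1},
\]
and hence $g\ge\psi(\rho)$.

As $\psi$ is nondecreasing, each pick lowers $\int_{\eps Q}^{\rho}dy/\psi(y)$ by at least one. On $I_j$, the function $\psi$ equals $\tau_j$ over a length $k_j(\tau_{j-1}-\tau_j)$. On the rest of $I_j$ it rises linearly to $\tau_{j-1}$, with slope $1/(k-k_j)$. Thus
\[
\int_{I_j}\frac{dy}{\psi(y)}=k_j\big(e^{L/p}-1\big)+(k-k_j)\frac Lp=\frac{kL}{p}+k_j\,\phi(L/p).
\]
Summing over $j$ gives $b<\int_{\eps Q}^Q dy/\psi(y)\le kL+dk\,\phi(L/p)$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
By Claim~\ref{clm:size}, it remains to bound the resources. Condition on $P_1,\dots,P_{j-1}$. This fixes $S$ at the start of stage $j$, and the probability $\pi_j(e)$ that $e\in P_j$. The event that the greedy step on $P_j\cup\{e\}$ picks $e$ is independent of whether $e\in P_j$. Therefore
\[
\pi_j(e)\Pr[e\text{ is overlooked in stage }j]\le\Pr[e\text{ is picked in greedy step }j].
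\]
There are at most $b$ picks in total, so
\begin{equation}\label{eq:sampling}
\E\sum_j\ \sum_{e\text{ overlooked in stage }j}\pi_j(e)\le b .
\end{equation}
Initially $\sum_e\pi_2(e)=mB^{1-d}=bB$. Overlooking $e$ in stage $j$ raises this sum by at most $B\pi_j(e)$. Hence $\E|P_j|\le2bB$ for every $j$.

In a stream, each stage takes one pass, and we store only $S$ and the current sample. We abort if the samples have total size above $20pbB$. By Markov's inequality this has probability at most $1/10$.

In MapReduce, let $d=2$, so that $bB=\sqrt{bm}$. All sampling probabilities are at least $1/B$. By~\eqref{eq:sampling}, the expected total number of overlooked elements is at most $bB$. Only the elements overlooked in stage $j$ can be picked in threshold step $j$, so it is enough to scan these, in a fixed order.

Split $V$ evenly among the machines and give $P_1$ to all of them. In round $j\le p$, every machine performs threshold step $j-1$ (if $j\ge2$) and greedy step $j$, and all obtain the same $S$. Each machine then finds the overlooked elements in its own part and draws its share of $P_{j+1}$. Both sets are copied to all machines. Round $p+1$ performs the last threshold step. Markov's inequality again gives the memory bound.
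\end{proof}

\paragraph{Remarks.}
If only an upper bound $K$ on $k^*$ is known, run the estimates $k=\lfloor(1+\alpha)^i\rfloor\le(1+\alpha)K$ in parallel and return the smallest successful set. This costs a factor $1+\alpha$ in the ratio and no extra pass or round. With $p=1$, the streaming version is the threshold rule of~\cite{NBB16}.

\section{Lower Bound}\label{sec:lb}

This section proves Theorem~\ref{thm:lower}. The instance has $p+1$ levels, each with rare \emph{keys} and common \emph{fillers}. The optimum consists of keys from all levels. Elements beyond level $j$ look exactly like fillers of level $j$, unless a query contains many of them or many keys of level $j$. Bringing those keys to one machine takes a round. So the keys of the last level are never collected, and we show that every solution without them falls short.

Section~\ref{sec:phased} gives a model that contains both kinds of algorithms. Section~\ref{sec:rates} constructs a continuous coverage problem, and Section~\ref{sec:reduction} turns it into an instance of SC. Section~\ref{sec:final} completes the proof.

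\subsection{Phased Algorithms}\label{sec:phased}

Split $V$ into blocks $V_1,\dots,V_{p+1}$ of size at least $\lfloor m/(p+1)\rfloor$. A \emph{phased algorithm} runs in $p+1$ phases and remembers every oracle answer. At the start of phase $j$, it names some sets of at most $M$ elements, called \emph{workspaces}. During the phase, it may query any set $A$ such that $A\cap V_j$ lies in one of these workspaces. Its output counts as a query of the last phase.

\begin{observation}\label{obs:phased}
A $(p+1)$-round MapReduce algorithm is a phased algorithm with one workspace per machine. A $p$-pass algorithm on the stream $V_{p+1},V_p,\dots,V_1$ is a phased algorithm with one workspace per phase.
\end{observation}

\begin{proof}
In MapReduce, the phases are the rounds. In a stream, let phase $j+1$ begin when pass $j$ reaches $V_j$. Then no element of $V_j$ arrives during phase $j$. So the memory content at the start of the phase serves as its workspace.
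\end{proof}

\subsection{A Continuous Coverage Problem}\label{sec:rates}

Let $q\in(0,1)$ be a parameter, and put $\gamma=1-q$, $u=q/2$ and $\kappa=1/(2p)$. Let $\kappa_j=\kappa$ for $j\le p$, and $\kappa_{p+1}=1/2$. For $1\le j\le p$, put
\[
t_j=1-j\kappa\ge\tfrac12,\qquad \theta_j=u\kappa/t_j\le u .
\]
The universe to be covered is a probability space of points $(J,\sigma_1,\dots,\sigma_p)$. The \emph{owner} $J$ has $\Pr[J=j]=\kappa_j$, so $\Pr[J>j]=t_j$. Given $J$, the bits $\sigma_j$ are independent. We set $\sigma_j=0$ if $j>J$ and $\sigma_j=1$ if $j=J$. If $j<J$, then $\sigma_j=1$ with probability $\theta_j$. Thus $\sigma_j$ is a noisy signal that the owner is $j$. Let $\mathcal G_j$ be the $\sigma$-algebra generated by $\min(J,j)$ and $\sigma_1,\dots,\sigma_j$.

Level $j$ has a key type $X_j$ and a filler type $Z_j$, for $1\le j\le p+1$. Each type covers each point at a certain \emph{rate}. The keys have $\lambda(X_j)=\mathbf 1[J=j]/\kappa_j$. For $j\le p$, the fillers have
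\begin{equation}\label{eq:rates}
\lambda(Z_j)=\frac{\Pr[J>j\mid\mathcal G_j]}{t_j}=\frac1{t_j}\cdot
\begin{cases}
0&\text{if }J<j,\\
u/(1+u)&\text{if }J\ge j\text{ and }\sigma_j=1,\\
1&\text{if }J>j\text{ and }\sigma_j=0 .
\end{cases}
\end{equation}
Finally, $\lambda(Z_{p+1})=\lambda(Z_p)$. A nonnegative vector $x$, indexed by the types, leaves the fraction $\E\,e^{-\langle\lambda,x\rangle}$ of the universe uncovered.

\begin{claim}\label{clm:martingale}
For $j\le p$, the rates of $Z_1,\dots,Z_j$ and $X_1,\dots,X_{j-1}$ are $\mathcal G_j$-measurable, and
\[
\E[\lambda(X_{j+1})\mid\mathcal G_j]=\E[\lambda(Z_{j+1})\mid\mathcal G_j]=\lambda(Z_j).
\]
\end{claim}

\begin{proof}
Measurability is immediate. Given $J>j$, the owner is independent of $\sigma_1,\dots,\sigma_j$. Hence $\Pr[J=i\mid\mathcal G_j]=\kappa_i\lambda(Z_j)$ for all $i>j$. The case $i=j+1$ gives the identity for $X_{j+1}$. If $j<p$, summing over $i>j+1$ and using $\mathcal G_j\subseteq\mathcal G_{j+1}$ gives it for $Z_{j+1}$. For $Z_{p+1}$ it holds by definition.
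\end{proof}

\begin{claim}\label{clm:gap}
Under hypothesis (a) or (b) of Theorem~\ref{thm:lower}, there are $q$ and $\eps'>\eps$ such that $\E\,e^{-\langle\lambda,x\rangle}\ge\eps'$ for every $x\ge0$ that has $\|x\|_1\le\beta$ and puts no mass on $X_{p+1}$.
\end{claim}

\begin{proof}
We change the measure so that every type except $X_{p+1}$ has mean rate $q$. Let $\Pr'[J=j]=q\kappa$ for $j\le p$. Then $t'_j=\Pr'[J>j]=\gamma+qt_j\ge t_j$. Generate the bits as before, with $\theta_j$ replaced by $a/t'_j$, where
\[
a=(1+u)\gamma+qu\kappa .
\]
This is a probability, since $a\le\gamma+u\le t'_j$. For $j\le p$ we have $\E'\lambda(X_j)=q$, and by~\eqref{eq:rates},
\[
\E'\lambda(Z_j)=\frac1{t_j}\Big(t'_j-a+\frac{u}{1+u}(a+q\kappa)\Big)=\frac{t'_j-\gamma}{t_j}=q .
\]
Let $\KL$ be the relative entropy of $\Pr'$ with respect to $\Pr$. By Jensen's inequality,
\[
\E\,e^{-\langle\lambda,x\rangle}\ge\exp\big(-\E'\langle\lambda,x\rangle-\KL\big)\ge\exp(-q\beta-\KL)=:\eps' .
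\]
So it suffices to find $q$ with $\beta<(L-\KL)/q$.

\emph{Hypothesis (a).} The likelihood ratio of $J$ is $1-\gamma$ or $1+\gamma$, each on a set of probability $1/2$. By the chi-square bound, $J$ contributes at most $\gamma^2$ to $\KL$. For the bits, put $a_j=t'_j\theta_j$ and $s_j=a-a_j=\gamma(1+u-\theta_j)$. Then
\[
0\le s_j\le\tfrac32\gamma,\qquad a_j\ge\frac{q}{4p},\qquad t'_j-a_j\ge\tfrac14 .
\]
By the chain rule and $\ln(1+y)\le y$, bit $j$ contributes
\[
(a_j+s_j)\ln\Big(1+\frac{s_j}{a_j}\Big)+(t'_j-a_j-s_j)\ln\Big(1-\frac{s_j}{t'_j-a_j}\Big)
\le s_j\ln\Big(1+\frac{s_j}{a_j}\Big)+\frac{s_j^2}{t'_j-a_j}.
\]
Write $v=\gamma/q$ and $\Lambda=\ln(1+6pv)$. By concavity, $\Lambda\ge\ln(1+6\gamma)\ge1.9\gamma$. Thus
\[
\KL\le\tfrac32p\gamma\Lambda+(9p+1)\gamma^2\le7p\gamma\Lambda .
\]
Since $1/q=1+v$, we get $(L-\KL)/q\ge L+v(L-7p\Lambda)$. Choose $q$ so that $\Lambda=L/(14p)$, that is, $v=(e^\Lambda-1)/(6p)$. Then
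\[
\frac{L-\KL}{q}\ge L+\tfrac76\Lambda(e^\Lambda-1)\ge L+2\phi(\Lambda)>\beta,
\]
where the middle inequality follows by comparing power series.

\emph{Hypothesis (b).} Let $q=8ep\,\eps^{1/p}$, and suppose first that $q<1$. As $\theta_j\ge q/(4p)$, the likelihood ratio is at most $2(4p/q)^p$. So $\KL\le p\ln(8p/q)=L-p$, and $(L-\KL)/q\ge\eps^{-1/p}/(8e)>\beta$.

If $q\ge1$, then (a) holds. Indeed, for $p\le L$ we have $\beta<p\le L$, and for $p>L$ we have $\beta<e/22<\ln2\le L$.
\end{proof}

\subsection{Reduction to Submodular Cover}\label{sec:reduction}

Fix $q$ and $\eps'$ as in Claim~\ref{clm:gap}. A \emph{configuration} assigns a type to each element of $V$. We write $X_j$ and $Z_j$ also for the sets of elements of these types, and $Y_j$ for the set of elements of level greater than $j$. Thus $Y_0=V$ and $Y_{p+1}=\emptyset$. A configuration also specifies \emph{planted} sets $O_j\subseteq X_j$ with $|O_j|=\kappa_jk$. Their union $O$ has size $k$.

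Given constants $R$ and $\delta$, call a set $A$ \emph{$j$-safe} if
\[
|A|\ge Rk,\qquad\text{or}\qquad |A\cap O|\le\delta k\ \text{ and }\ |A\cap(X_j\cup Y_j)|\le\delta k .
\]

\begin{claim}\label{clm:function}
There are constants $R>\max(1,\beta)$ and $\delta\in(0,1)$, depending only on $p,\eps,\beta$, with the following property. To every configuration we can assign a normalized monotone submodular function $f:2^V\to[0,1]$ and set functions $f_1,\dots,f_{p+1}$ such that:
\begin{enumerate}
\item[(i)] $f(O)=1$;
\item[(ii)] $f_j$ is determined by the sets $\mathcal K_j=(X_1,Y_1,\dots,X_{j-1},Y_{j-1},X_j)$;
\item[(iii)] $f(A)=f_j(A)$ for every $j$-safe $A$;
\item[(iv)] $f(A)<1-\eps$ for every $(p+1)$-safe $A$ with $|A|\le\beta k$.
\end{enumerate}
\end{claim}

\begin{proof}
Choose $\nu>0$ with $\nu\ln(1+\beta)<(\eps'-\eps)/2$, and let $R=e^{1/\nu}>1+\beta$. The \emph{profile} of $A$ is $z(A)=(x,o)$. Here $x$ lists, for each type, the number of non-planted elements of $A$ divided by $k$, and $o_j=|A\cap O_j|/k$. We work on the compact convex set
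\[
\mathcal D=\{z=(x,o)\ge0:\ \|z\|_1\le R+2,\ o_j\le\kappa_j\text{ for all }j\}.
\]
In this proof, implied constants depend only on $p,\eps,\beta$.

\emph{Step 1: the coverage function and its approximations.} Let
\[
F(x,o)=1-\E\big[(1-o_J/\kappa_J)\,e^{-\langle\lambda,x\rangle}\big].
\]
For $1\le j\le p+1$, let $\Pi_jz$ be the vector of type masses obtained by counting planted elements as ordinary keys, and then counting all elements of $Y_j$ as being of type $Z_j$. Put
\[
F_j(z)=1-\E\,e^{-\langle\lambda,\Pi_jz\rangle},\qquad F_{p+2}=F .
\]
On $\mathcal D$, each $F_j$ is smooth, takes values in $[0,1]$ and vanishes at $0$. Its first partial derivatives are nonnegative, and all its second partial derivatives are nonpositive.

Let $D_j=F_{j+1}-F_j$. For $j\le p$, let $h_j(z)$ be the total mass on $X_j\cup Y_j$, planted or not. Let $h_{p+1}(z)=\|o\|_1$. We claim that $D_j$ and all its first partial derivatives vanish wherever $h_j=0$.

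For $j=p+1$, this follows by differentiating at $o=0$. For $j\le p$ and $h_j=0$, the vectors $\Pi_jz$ and $\Pi_{j+1}z$ are equal. Also, $W=e^{-\langle\lambda,\Pi_jz\rangle}$ is $\mathcal G_j$-measurable. Each partial derivative of $D_j$ is then either $0$, or $\E[(\lambda(T)-\lambda(Z_j))W]$ with $T\in\{X_{j+1},Z_{j+1}\}$. The latter is $0$ by Claim~\ref{clm:martingale}. Taylor's theorem now gives, throughout $\mathcal D$,
\begin{equation}\label{eq:taylor}
|D_j|=O(h_j^2),\qquad|\partial D_j|=O(h_j).
\end{equation}

\emph{Step 2: making the approximations exact.} Let $\zeta\in(0,1)$ be a small constant, chosen below. Fix a smooth nondecreasing function $\chi$ that is $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$. Put
\[
\chi_1(h)=\chi\Big(2+\frac{\ln(h/\zeta)}N\Big),\qquad\chi_2(h)=\chi\Big(1+\frac{\ln(h/\zeta)}N\Big),
\]
with value $0$ at $h=0$. Take $N$ so large that $|h\chi_i'(h)|\le\zeta$ and $|h^2\chi_i''(h)|\le\zeta$ for all $h$. Let $\delta=\zeta e^{-2N}$ and $\delta'=\zeta e^{-N}$. Then $\chi_1$ rises from $0$ to $1$ on $[\delta,\delta']$, and $\chi_2$ does so on $[\delta',\zeta]$. Define
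\[
w_{p+1}=\chi_2(h_{p+1}),\qquad w_j=1-(1-\chi_1(h_j))(1-w_{p+1})\quad(1\le j\le p),
\]
together with $w_0=1$ and $w_{p+2}=0$. Let
\[
G=F_1+\sum_{j=1}^{p+1}w_jD_j=\sum_{j=1}^{p+2}(w_{j-1}-w_j)F_j .
\]
Since $h_1\ge\dots\ge h_p$, the $w_j$ are nonincreasing in $j$. So at every point, $G$ is a convex combination of the $F_j$.

For $1\le j\le p+1$ we have $h_j|\partial w_j|\le2\zeta$ and $h_j^2|\partial^2w_j|\le4\zeta$. For $j=p+1$ this is clear. For $j\le p$, expand by the product rule. A term containing a derivative of $\chi_2$ is nonzero only if $h_j\le\delta'\le h_{p+1}$, so the bounds follow.

By~\eqref{eq:taylor}, each first or second partial derivative of $G$ is therefore within $O(\zeta)$ of a convex combination of the same derivatives of the $F_j$. Moreover, $F-G=\sum_{j=1}^{p+1}(1-w_j)D_j$, and $w_j<1$ implies $h_j\le\zeta$. Hence
\begin{equation}\label{eq:almost}
\partial G\ge-O(\zeta),\qquad\partial^2G\le O(\zeta),\qquad|F-G|=O(\zeta).
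\end{equation}

\emph{Step 3: the set function.} Let $H(z)=G(z)+\nu\ln(1+\|z\|_1)$. On $\mathcal D$, the added term has first partial derivatives at least $\nu/(R+3)$, and second ones at most $-\nu/(R+3)^2$. So for small $\zeta$, we have $\partial H\ge0$ and $\partial^2H\le0$. Define
\[
f(A)=\begin{cases}\min\{1,H(z(A))\}&\text{if }|A|<Rk,\\ 1&\text{otherwise.}\end{cases}
\]
As $H\ge1$ when $\|z\|_1\ge R$, the first formula is valid whenever $z(A)\in\mathcal D$.

It suffices to check monotonicity and submodularity on the sets $A$, $A\cup\{e\}$, $A\cup\{e'\}$ and $A\cup\{e,e'\}$. If $|A|\ge Rk$, all four values are $1$. Otherwise all four profiles lie in $\mathcal D$. The required inequalities then hold for $H$ by the signs of its derivatives, and truncation at $1$ preserves them. Also $f(\emptyset)=0$.

At $z(O)$ we have $w_1=\dots=w_{p+1}=1$, so $G=F=1$. This proves (i). Define $f_j$ in the same way as $f$, with $G$ replaced by
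\[
F_1+\sum_{i<j}\chi_1(h_i)D_i .
\]
This expression involves only $F_1,\dots,F_j$ and $h_1,\dots,h_{j-1}$, which proves (ii). If $A$ is $j$-safe and $|A|<Rk$, then $w_i=\chi_1(h_i)$ for $1\le i<j$, and $w_i=0$ for $i\ge j$. This proves (iii).

For (iv), delete from $A$ its at most $2\delta k$ elements in $O\cup X_{p+1}$. This changes $F$ by $O(\delta)=O(\zeta)$, and Claim~\ref{clm:gap} applies to what remains. By~\eqref{eq:almost},
\[
f(A)\le1-\eps'+\nu\ln(1+\beta)+O(\zeta),
\]
which is below $1-\eps$ for small $\zeta$.
\end{proof}

\subsection{Lower bound for the Submodular Cover Problem}\label{sec:final}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
By Observation~\ref{obs:phased}, we may consider a phased algorithm. Fix its random bits, and make it halt if it would ever exceed its resource bounds.

\emph{The instance.} Let $\pi=\delta/(4eR)$ and $\pi'=\pi k/M$. Starting from $Y_0=V$, do the following for $j=1,\dots,p+1$, with independent choices. Each element of $Y_{j-1}\cap V_j$ joins $X_j$ with probability $\pi'$. Next, if $j\le p$, each element of $Y_{j-1}\setminus X_j$ joins $Y_j$ with probability $\pi$. The rest of $Y_{j-1}$ forms $Z_j$.

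Call the outcome \emph{valid} if $|X_j|\ge k/\pi$ for all $j$. For small $c$,
\[
\E|X_j|=\pi^{j-1}\pi'|V_j|\ge2k/\pi,
\]
because $M\le cm$. By the Chernoff bound, the outcome is valid with probability at least $1/2$. In that case, choose each $O_j\subseteq X_j$ uniformly and independently, and let $f$ be given by Claim~\ref{clm:function}. With $Q=1$, part (i) gives $k^*\le k$.

\emph{A tail bound.} Let $U$ be a random set with $\Pr[T\subseteq U]\le\pi_0^{|T|}$ for all $T$. Let $A$ be a fixed set with $|A|\pi_0\le\delta k/(4e)$. With $t=\lceil\delta k/2\rceil$,
\begin{equation}\label{eq:tail}
\Pr\big[|A\cap U|\ge\delta k/2\big]\le(e|A|\pi_0/t)^t\le2^{-\delta k/2}.
\end{equation}

\emph{The ideal run.} Run the algorithm with the queries of phase $j$ answered by $f_j$. By (ii), everything up to the end of phase $j$ is a function of $\mathcal K_j$. Let $\mathcal K_0$ be empty. We apply~\eqref{eq:tail} three times.
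\begin{itemize}
\item Given $\mathcal K_{j-1}$, the workspaces of phase $j$ are fixed. Elements join $X_j$ independently with probability at most $\pi'$, and $M\pi'=\pi k$. So~\eqref{eq:tail} applies to each workspace, with $U=X_j$.
\item Given $\mathcal K_j$, the queries of phase $j$ are fixed. Elements join $Y_j$ independently with probability at most $\pi$. So it applies to each query of size below $Rk$, with $U=Y_j$.
\item Given a valid assignment of all the types, every query is fixed, and $\Pr[T\subseteq O]\le\pi^{|T|}$. So it applies to each query of size below $Rk$, with $U=O$.
\end{itemize}
By the union bound, the probability that the outcome is valid and one of these bad events occurs is at most $O(p)\,2^{ck-\delta k/2}$.

Suppose that the outcome is valid and no bad event occurs. As $X_j\subseteq V_j$, the elements of $X_j$ in a query of phase $j$ lie in one workspace. So every query of phase $j$ is $j$-safe. By (iii) and induction on the queries, the run on $f$ coincides with the ideal run. Its output is $(p+1)$-safe, so by (iv) the algorithm fails.

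For small $c$ and $k\ge1/c$, the success probability conditioned on validity is thus at most $2^{-ck}$. Averaging over the random bits gives a fixed valid instance with the same bound.
\end{proof}

\section{Example Applications}

We apply the two theorems to two standard problems.

\subsection{Maximization under a cardinality constraint}

Given $k$, the goal here is to approximate $\mathrm{OPT}=\max_{|S|\le k}f(S)$.

\begin{corollary}
Let $p\ge1$ and $d\ge2$.
\begin{enumerate}
\item The ratio $1-1/e-d/p^2$ is achievable with probability $9/10$ in $p+1$ passes, with memory $O(p^3k^{1-1/d}m^{1/d}\log2k)$. For $d=2$, it is also achievable in $p+2$ MapReduce rounds with this memory per machine.
\item For fixed $p$, no algorithm with $p$ passes or $p+1$ rounds, memory $o(m)$, and polynomially many machines and oracle calls has expected ratio $1-1/e-1/(600p^2)$.
\end{enumerate}
Hence the ratio $1-1/e-\eta$ takes $\Theta(1/\sqrt\eta)$ rounds, and $\Theta(1/\sqrt\eta)$ passes for every fixed $d$.
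\end{corollary}

\begin{proof}
For the first part, assume $p^2>d$, as there is nothing to prove otherwise. One pass or round finds $\max_ef(\{e\})$, which is within a factor $k$ of OPT. Then try $O(p^2\log2k)$ values of $Q$ in parallel, one of which lies in $[(1-\frac1{2p^2})\mathrm{OPT},\mathrm{OPT}]$. Return the best set among the runs that do not abort.

Take $L=1-d/p^2$. Since $\phi(x)\le x^2$ on $[0,1]$, we have $b\le k$, so every run is feasible. By Theorem~\ref{thm:upper} and $1-e^{-L}\ge(1-1/e)L$, the right value of $Q$ gives ratio at least
\[
\Big(1-\frac1e\Big)\Big(1-\frac d{p^2}\Big)\Big(1-\frac1{2p^2}\Big)\ge1-\frac1e-\frac d{p^2}.
\]

For the second part, take $L=1-1/(200p^2)$ and $\beta=1$. As $2\phi(x)\ge x^2$, hypothesis (a) of Theorem~\ref{thm:lower} holds. Take $k$ of order $\log^2m$. The hard instance has $\mathrm{OPT}=1$. With probability $1-o(1)$, the output has value below $1-e^{-L}\le1-1/e-1/(200ep^2)$.
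\end{proof}

\subsection{Exact covers}

Suppose that $f$ and $Q$ are integers, as in the Dominating Set and Vertex Cover problems of~\cite{NBB16}. With $\eps=1/(3Q)$, a partial cover is an exact cover. Take $d=2$ and $p=\lceil2L/\ln L\rceil$, so that $\phi(L/p)\le\sqrt L$. Theorem~\ref{thm:upper} and the remarks after its proof give an exact cover of size $(1+o(1))\,k^*\ln Q$ as $Q\to\infty$. It is found in $O(\log Q/\log\log Q)$ passes or rounds.

\section{Conclusion}

We have determined the trade-off between rounds and solution size for Submodular Cover in MapReduce and in streams with polynomial memory, up to a constant factor in the number of rounds or passes. Running greedy on a reweighted sample before each threshold pass is enough to attain it. In particular, the ratio $1-1/e$ for maximization can be approached quadratically faster than was known. In the value oracle model with memory $o(m)$ and polynomially many calls, no fixed number of rounds reaches it. We did not optimize the factor $14$. The exact ratio for a given number of rounds, and the optimal dependence on $d$, remain open.

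\end{document}
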